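# The centralizer of a generic measure-preserving transformation is unique up to conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is one closed abelian subgroup of $\operatorname{Aut}(\mu)$ to which the centralizer of a generic measure-preserving transformation is conjugate, and that this subgroup is a Lévy group. The same subgroup is generated, up to conjugacy, by a generic action of any countable abelian group of unbounded exponent. We prove the corresponding theorems for nonsingular transformations and for isometries of the Urysohn space. This answers a question of Melleray and Tsankov, also raised by Solecki and by Pestov, and a question of Glasner and Weiss. The method is a two-sided form of Ageev's criterion for locally dense points.

## 1. Introduction

Let $(X,\mu)$ be a standard atomless probability space and $\mathbb U$ the Urysohn space. Throughout, $G$ is one of three Polish groups:

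- $\operatorname{Aut}(\mu)$, the measure-preserving automorphisms, with the weak topology;
- $\operatorname{Aut}^*(\mu)$, the nonsingular automorphisms, with the weak topology;
- $\operatorname{Iso}(\mathbb U)$, with the topology of pointwise convergence.

For a countable abelian group $\Gamma$, let $\mathcal R(\Gamma)=\operatorname{Hom}(\Gamma,G)$. This is a Polish space on which $G$ acts by conjugation, written $g\cdot\alpha$. Put $H_\alpha=\overline{\alpha(\Gamma)}$. We identify $\mathcal R(\mathbb Z)$ with $G$, so that $H_g=\overline{\langle g\rangle}$. A property is *generic* if it holds on a comeager set. The group $\Gamma$ is *unbounded* if $n\Gamma\ne0$ for all $n\ge1$.

We consider two questions.

**Question 1** (Melleray–Tsankov [MT, Question 1.3]). For $G=\operatorname{Aut}(\mu)$ or $\operatorname{Iso}(\mathbb U)$, is there a Polish group $H$ such that $H_g\cong H$ for generic $g\in G$?

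As noted in [MT], Solecki and Pestov also raised this for $\operatorname{Aut}(\mu)$. See also [GH].

**Question 2** (Glasner–Weiss [GW]). Is $H_T$ a Lévy group for generic $T\in\operatorname{Aut}(\mu)$?

A Polish group is *Lévy* if it has an increasing sequence of compact subgroups $K_n$ with dense union whose Haar probability measures $m_n$ concentrate. This means that $m_n(VB_n\cap K_n)\to1$ whenever $V$ is an open identity neighbourhood and $B_n\subseteq K_n$ are Borel sets with $\liminf m_n(B_n)>0$.

### Previous results

For generic $T\in\operatorname{Aut}(\mu)$ the following was known.

- $H_T$ is the centralizer of $T$ (Chacon–Schwartzbauer [CS]).
- $H_T$ is extremely amenable ([GW], [MT]). This is weaker than being Lévy.
- $H_T$ contains an increasing sequence of tori with dense union (Solecki [S1]). Even together with extreme amenability, this does not imply the Lévy property [FS].
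- $H_T$ is not isomorphic to $L^0(\mathbb T)$, the group of measurable circle-valued functions on $[0,1]$ (Solecki [S2]). This ruled out the natural candidate in Question 1 without deciding the question.

Melleray and Tsankov proved the first two statements for $\operatorname{Iso}(\mathbb U)$ as well. They also answered the analogue of Question 1 for the unitary group, where the generic group is $L^0(\mathbb T)$. Recently Carroy and Melleray [CM, §8] asked whether the centralizer of a generic isometry of $\mathbb U$ is Lévy. They also left open whether torsion is dense in the centralizer of a generic nonsingular automorphism.

### New results

**Theorem A.** *Let $G$ be $\operatorname{Aut}(\mu)$, $\operatorname{Aut}^*(\mu)$ or $\operatorname{Iso}(\mathbb U)$. There is a closed maximal abelian subgroup $\mathbb A_G\le G$ such that, for every unbounded countable abelian group $\Gamma$, the set*
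$$\{\alpha\in\mathcal R(\Gamma): H_\alpha\text{ is conjugate in }G\text{ to }\mathbb A_G\}$$
*is comeager. In particular, for generic $g\in G$, the group $H_g$ is the centralizer of $g$ and is conjugate to $\mathbb A_G$.*

**Theorem B.** *In all three cases $\mathbb A_G$ is a Lévy group, with respect to an increasing sequence of finite subgroups.*

Theorem A answers both cases of Question 1 positively, with conjugacy in place of isomorphism. Unboundedness is necessary, since a finite exponent passes to closures and $\mathbb A_G$ has no finite exponent. Theorem B answers Question 2 and the two questions from [CM] just mentioned.

A generic pair of transformations is disjoint [dJ]. Nevertheless, Theorem A has the following consequence.

**Corollary C.** *There is a comeager set $\mathcal G\subseteq\operatorname{Aut}(\mu)$ such that, for any $S,T\in\mathcal G$, some conjugate $T'$ of $T$ satisfies $H_{T'}=H_S$. Thus $S$ and $T'$ commute, have the same invariant sub-$\sigma$-algebras, and have the same self-joinings of every order.*

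### The method

Ageev [A, Theorem 4.1] showed that an abelian action is a locally dense point for restriction to a subgroup whenever the group and the subgroup have the same closure. He applied this to translation actions on the infinite torus. The technique of locally dense points goes back to King's paper [Ki] and was developed further in [MT].

We apply Ageev's idea to two subgroups at once. Start with actions $\alpha_0,\beta_0$ having the same closure, and perturb them independently to $\alpha,\beta$. The perturbed actions need not commute. However, each still contains approximations to any prescribed finite set of elements of the common closure. We use these approximations to embed $\alpha$ and $\beta$ into a commuting pair by two embeddings that almost agree. A category argument then gives exact conjugacy of the generic closures.

## 2. Preliminaries

We use standard descriptive set theory [Ke]: the Baire property of analytic sets, the Kuratowski–Ulam theorem, the topological zero–one law, and the fact that a real semicontinuous function on a Polish space has a comeager set of continuity points. We also use four published results.

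**(F1)** If $\Gamma$ is countably infinite and abelian, every essentially free measure-preserving action of $\Gamma$ has a dense conjugacy class in $\operatorname{Hom}(\Gamma,\operatorname{Aut}(\mu))$ ([FW]; see [MT, §5]).

**(F2)** If $\Gamma$ is countable, abelian and unbounded, and $G$ is $\operatorname{Aut}(\mu)$ or $\operatorname{Iso}(\mathbb U)$, then $\{\alpha:H_\alpha\cong L^0(\mathbb T)\}$ is dense in $\mathcal R(\Gamma)$ [MT, Theorem 1.4].

**(F3)** For such $\Gamma$, the homomorphisms with dense image are dense in $\operatorname{Hom}(\Gamma,L^0(\mathbb T))$ [MT, Proposition 2.4].

**(F4)** Every isometric action of a countable group on a separable metric space embeds, isometrically and equivariantly, in an isometric action on $\mathbb U$ (Katětov's construction; see [U]).

The following is the basic lemma on locally dense points.

**Lemma 2.1.** *Let $f:P\to Q$ be a continuous map of Polish spaces. If the image of every nonempty open set is somewhere dense, then preimages of meager sets are meager.*

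*Proof.* The preimage of a closed nowhere dense set is closed and, by hypothesis, has empty interior. ∎

### Limits of automorphisms

A nonsingular isomorphism $T:(Y,\nu)\to(Y',\nu')$ induces the unitary operator
$$U_Tf=(dT_*\nu/d\nu')^{1/2}\,f\circ T^{-1}.$$
The weak topologies on $\operatorname{Aut}(\mu)$ and $\operatorname{Aut}^*(\mu)$ are induced by the strong operator topology. So in every case $G$ is a group of isometries of a metric space $(\mathbb M,d)$, with the topology of pointwise convergence. Here $\mathbb M=L^2(X,\mu)$ or $\mathbb M=\mathbb U$.

Let $\overline G$ be the set of maps $\mathbb M\to\mathbb M$ that are pointwise limits of sequences in $G$. These maps are isometric embeddings. If $g_n\to i$ pointwise, then for $h,h'\in G$ and $m\in\mathbb M$,
$$d(g_n^{-1}h'g_nm,\,hm)=d(h'g_nm,\,g_nhm)\longrightarrow d(h'im,\,ihm).\tag{1}$$
We write $i\alpha=\alpha'i$ if $i\alpha(\gamma)=\alpha'(\gamma)i$ for all $\gamma$. In that case (1) gives $g_n^{-1}\cdot\alpha'\to\alpha$.

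For $G=\operatorname{Iso}(\mathbb U)$, every isometric self-embedding belongs to $\overline G$, since isometries between finite subsets of $\mathbb U$ extend to elements of $G$. For measure spaces we use the following.

**Lemma 2.2.** *Let $Y$ be a standard probability space, possibly with atoms. There are measure-preserving isomorphisms $\theta_n:X\to X\times Y$ with $U_{\theta_n}f\to f\otimes1$ for all $f\in L^2(X)$.*

*Proof.* Take a refining, generating sequence of finite partitions $\mathcal P_n$ of $X$. Let $\theta_n$ map each $P\in\mathcal P_n$ onto $P\times Y$. If $f$ is $\mathcal P_k$-measurable, then $U_{\theta_n}f=f\otimes1$ for $n\ge k$. Such functions are dense. ∎

**Lemma 2.3.** *Statements (F1) and (F2) also hold with $\operatorname{Aut}^*(\mu)$ in place of $\operatorname{Aut}(\mu)$.*

*Proof.* Let $\pi_0$ be a free measure-preserving action of $\Gamma$, let $\pi$ be a nonsingular action, and let $F\subseteq\Gamma$ be finite and nonempty. By freeness there is a set $B$ with $0<\mu(B)<1/|F|$ whose translates $\pi_0(u)B$, $u\in F$, are disjoint.

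Give $Y=F\sqcup\{*\}$ the uniform measure, and fix a nonsingular isomorphism $\kappa:X\to B$. Define a nonsingular isomorphism $S:X\times Y\to X$ by
$$S(x,u)=\pi_0(u)\,\kappa\,\pi(u)^{-1}x\qquad(u\in F),$$
and by mapping $X\times\{*\}$ onto the rest of $X$. Then $S^{-1}\pi_0(\gamma)S$ sends $(x,u)$ to $(\pi(\gamma)x,u+\gamma)$ whenever $u,u+\gamma\in F$.

Put $i(f)=U_S(f\otimes1)$. By Lemma 2.2, $i\in\overline G$. The functions $U_{S^{-1}\pi_0(\gamma)S}(f\otimes1)$ and $(U_{\pi(\gamma)}f)\otimes1$ both have norm $\|f\|$, and they agree on $X\times(F\cap(F+\gamma))$. Therefore
$$\|U_{\pi_0(\gamma)}i(f)-i(U_{\pi(\gamma)}f)\|\le2\|f\|\left(1-\frac{|F\cap(F+\gamma)|}{|F|+1}\right)^{1/2}.$$
The right side tends to $0$ along a Følner sequence. By (1), $\pi$ is a limit of conjugates of $\pi_0$. This proves (F1) for $\operatorname{Aut}^*(\mu)$.

For (F2), recall that $\operatorname{Aut}(\mu)$ is closed in $\operatorname{Aut}^*(\mu)$. The closure of $\{\alpha:H_\alpha\cong L^0(\mathbb T)\}$ is conjugation invariant, and it contains $\pi_0$ by (F2) for $\operatorname{Aut}(\mu)$. It is therefore the whole space. ∎

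**Lemma 2.4.** *For countably infinite abelian $\Gamma$, the action of $G$ on $\mathcal R(\Gamma)$ is topologically transitive.*

*Proof.* By (F1) and Lemma 2.3, only $\operatorname{Iso}(\mathbb U)$ remains. Let $O_k$ be a neighbourhood of $\alpha_k$, for $k=1,2$. Choose finite sets $0\in F\subseteq\Gamma$ and $M\subseteq\mathbb U$ such that any action agreeing with $\alpha_k$ on $F\times M$ lies in $O_k$. Let $c$ exceed the diameters of both sets $\alpha_k(F)M$.

Take two copies of $(\mathbb U,\min(d,c))$, and put distance $c$ between points in different copies. Let $\Gamma$ act on the $k$-th copy by $\alpha_k$. By (F4), embed this action in an action $\pi$ on $\mathbb U$. The embedding of the $k$-th copy preserves $d$ on the finite set $\alpha_k(F)M$, so it agrees there with some $g_k\in G$. Then $g_k^{-1}\cdot\pi\in O_k$ for $k=1,2$. ∎

## 3. A two-sided criterion

In Sections 3–5, $\Gamma$ and $\Lambda$ are unbounded countable abelian groups. Define subsets of $\mathcal R(\Gamma)\times\mathcal R(\Lambda)$ by
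$$\mathcal C=\{(\alpha,\beta):\alpha(\Gamma)\text{ commutes with }\beta(\Lambda)\},\qquad
\mathcal E=\{(\alpha,\beta):H_\alpha=H_\beta\}.$$
The set $\mathcal C$ is closed and is naturally homeomorphic to $\mathcal R(\Gamma\times\Lambda)$. It contains $\mathcal E$.

**Lemma 3.1.** *$\mathcal E$ is a dense $G_\delta$ subset of $\mathcal C$.*

*Proof.* Each of the countably many conditions $\alpha(\gamma)\in H_\beta$ and $\beta(\lambda)\in H_\alpha$ is $G_\delta$. By (F2) for $\Gamma\times\Lambda$ and Lemma 2.3, every nonempty open subset of $\mathcal C$ contains a pair with values in a closed subgroup $L\cong L^0(\mathbb T)$. By (F3), arbitrarily small perturbations inside $L$ make both images dense in $L$. ∎

**Definition.** Let $M\subseteq\mathbb M$ be finite and nonempty, and let $\varepsilon>0$. A pair $(\alpha,\beta)\in\mathcal R(\Gamma)\times\mathcal R(\Lambda)$ is *$(M,\varepsilon)$-amalgamable* if there are $(\alpha',\beta')\in\mathcal C$ and $i,j\in\overline G$ such that
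$$i\alpha=\alpha'i,\qquad j\beta=\beta'j,\qquad d(im,jm)\le\varepsilon\quad(m\in M).\tag{2}$$
A pair $(\alpha_0,\beta_0)\in\mathcal C$ is *good* if, for every $(M,\varepsilon)$, it has a neighbourhood in the full product $\mathcal R(\Gamma)\times\mathcal R(\Lambda)$ consisting of $(M,\varepsilon)$-amalgamable pairs.

Since $i$ and $j$ are isometric, it suffices to check this for $M$ contained in a fixed dense subset of $\mathbb M$. Goodness is invariant under simultaneous conjugation by $g\in G$: replace $i,j,M$ by $ig^{-1},jg^{-1},gM$.

**Proposition 3.2.** *If good pairs are dense in $\mathcal C$, then*
$$\mathcal D=\{(\alpha,\beta):H_\alpha\text{ and }H_\beta\text{ are conjugate}\}$$
*is comeager in $\mathcal R(\Gamma)\times\mathcal R(\Lambda)$.*

*Proof.* Consider the continuous map
$$\Phi:\mathcal C\times G\to\mathcal R(\Gamma)\times\mathcal R(\Lambda),\qquad\Phi(\alpha,\beta,g)=(\alpha,g\cdot\beta).$$
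We check the hypothesis of Lemma 2.1 on a nonempty basic open set
$$O=\bigl(\mathcal C\cap(O_1\times O_2)\bigr)\times g_0V_0,$$
where $V_0$ is an identity neighbourhood. Conjugating the second coordinate by $g_0$ is a homeomorphism of the target, so we may assume $g_0=1$.

Choose a good pair $(\alpha_0,\beta_0)\in O_1\times O_2$. By continuity of conjugation, there are an open set $O_2'\ni\beta_0$, a finite set $M$ and $\varepsilon>0$ such that
$$V=\{g:d(gm,m)<2\varepsilon\text{ for all }m\in M\}$$
satisfies $V\subseteq V_0$ and $V^{-1}\cdot O_2'\subseteq O_2$. Let $W\subseteq O_1\times O_2'$ be an open neighbourhood of $(\alpha_0,\beta_0)$ consisting of $(M,\varepsilon)$-amalgamable pairs.

Fix $(\alpha,\beta)\in W$ and take $\alpha',\beta',i,j$ as in (2). Choose $g_n,h_n\in G$ with $g_n\to i$ and $h_n\to j$. Set
$$\alpha_n=g_n^{-1}\cdot\alpha',\qquad\beta_n=g_n^{-1}\cdot\beta',\qquad r_n=h_n^{-1}g_n.$$
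Then $(\alpha_n,\beta_n)\in\mathcal C$. By (1),
$$\Phi(\alpha_n,\beta_n,r_n)=(g_n^{-1}\cdot\alpha',\,h_n^{-1}\cdot\beta')\longrightarrow(\alpha,\beta).$$
Also $d(r_nm,m)=d(g_nm,h_nm)\to d(im,jm)\le\varepsilon$ for $m\in M$. So for large $n$ we have $r_n\in V$, $\alpha_n\in O_1$ and $r_n\cdot\beta_n\in O_2'$. Hence $\beta_n\in O_2$ and $(\alpha_n,\beta_n,r_n)\in O$. This proves $W\subseteq\overline{\Phi(O)}$.

By Lemma 3.1, $\mathcal E\times G$ is a dense $G_\delta$ subset of the domain. Its image is exactly $\mathcal D$. Thus $\mathcal D$ is analytic and, by Lemma 2.1, nonmeager. It is invariant under the coordinatewise action of $G\times G$, which is topologically transitive by Lemma 2.4. The zero–one law shows that $\mathcal D$ is comeager. ∎

## 4. Good pairs of transformations

**Proposition 4.1.** *For $G=\operatorname{Aut}(\mu)$ or $\operatorname{Aut}^*(\mu)$, good pairs are dense in $\mathcal C$.*

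*Proof.* Take $X=(\mathbb R/\mathbb Z)^{\mathbb N}$ with Haar measure.

*Step 1: two translation actions.* We claim that there are homomorphisms $a:\Gamma\to X$ and $b:\Lambda\to X$, both with dense image, such that $(\gamma,\lambda)\mapsto a(\gamma)+b(\lambda)$ is injective.

Write $a=(a_k)\in\widehat\Gamma^{\mathbb N}$. Its image fails to be dense exactly when $\sum n_ka_k=0$ for some nonzero finitely supported integer sequence $(n_k)$. For a fixed sequence, the solutions form a closed subgroup of the compact group $\widehat\Gamma^{\mathbb N}$. If this subgroup had interior, it would have finite index $q$. Then $qn_k\widehat\Gamma=0$, and hence $qn_k\Gamma=0$, for all $k$. This contradicts unboundedness. So a generic $a$ has dense image, and likewise a generic $b$.

For fixed $(\gamma,\lambda)\ne0$, the condition $a(\gamma)+b(\lambda)\ne0$ is open. It is dense because it can be arranged by changing one arbitrarily distant coordinate. Baire's theorem proves the claim.

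Let $\alpha_0(\gamma)$ and $\beta_0(\lambda)$ be the translations by $a(\gamma)$ and $b(\lambda)$. Together they form a free action of $\Gamma\times\Lambda$. By (F1) and Lemma 2.3, the conjugacy class of $(\alpha_0,\beta_0)$ is dense in $\mathcal C$. It remains to show that this pair is good.

*Step 2: the neighbourhood.* Fix a finite set $M\subseteq L^2(X)$ and $\varepsilon>0$. Write $f_y(x)=f(x+y)$. The map $y\mapsto f_y$ is continuous on the compact group $X$, and $U_{\alpha_0(\gamma)}f=f_{-a(\gamma)}$. Since $a$ and $b$ have dense images, there are Borel maps $s:X\to\Gamma$ and $t:X\to\Lambda$ with finite ranges such that
$$\|U_{\alpha_0(s(y))}f-f_y\|<\varepsilon/4,\qquad\|U_{\beta_0(t(x))}f-f_x\|<\varepsilon/4$$
for all $x,y\in X$ and $f\in M$. Because the ranges are finite, all $(\alpha,\beta)$ in some neighbourhood of $(\alpha_0,\beta_0)$ satisfy
$$\|U_{\alpha(s(y))}f-f_y\|<\varepsilon/2,\qquad\|U_{\beta(t(x))}f-f_x\|<\varepsilon/2\tag{3}$$
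for all such $x,y,f$.

*Step 3: the amalgam.* Fix $(\alpha,\beta)$ satisfying (3). On $X\times X$ the actions $\alpha\times\mathrm{id}$ and $\mathrm{id}\times\beta$ commute. Define
$$A(x,y)=(\alpha(s(y))x,\ y),\qquad B(x,y)=(x,\ \beta(t(x))y).$$
These are nonsingular automorphisms, and they preserve measure if $\alpha$ and $\beta$ do. Since $\Gamma$ and $\Lambda$ are abelian, $A$ commutes with $\alpha\times\mathrm{id}$ and $B$ commutes with $\mathrm{id}\times\beta$.

Fix a measure-preserving isomorphism $\theta:X\times X\to X$, and put
$$\alpha'=\theta(\alpha\times\mathrm{id})\theta^{-1},\qquad\beta'=\theta(\mathrm{id}\times\beta)\theta^{-1},$$
$$i(f)=U_\theta U_A(f\otimes1),\qquad j(f)=U_\theta U_B(1\otimes f).$$
Then $(\alpha',\beta')\in\mathcal C$, $i\alpha=\alpha'i$ and $j\beta=\beta'j$. With $\theta_n$ from Lemma 2.2 we have $\theta A\theta_n\in G$ and $U_{\theta A\theta_n}\to i$. So $i\in\overline G$, and similarly $j\in\overline G$.

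Finally,
$$U_A(f\otimes1)(x,y)=(U_{\alpha(s(y))}f)(x),\qquad U_B(1\otimes f)(x,y)=(U_{\beta(t(x))}f)(y).$$
For $f\in M$, (3) and Fubini's theorem show that both functions lie within $\varepsilon/2$, in $L^2(X\times X)$, of the function $(x,y)\mapsto f(x+y)$. Thus $\|i(f)-j(f)\|\le\varepsilon$, which proves (2). ∎

## 5. Good pairs of isometries

In this section $G=\operatorname{Iso}(\mathbb U)$. We glue two actions by a path metric. The difficulty is that gluing may shorten distances, so we first introduce a function that controls this.

Fix a finite nonempty set $M\subseteq\mathbb U$. Regard $w\in\mathbb Z_{\ge0}^{M\times M}$ as a multiset of pairs $(a_1,b_1),\dots,(a_n,b_n)$, where $n=|w|$ and $|\cdot|$ is the $\ell^1$ norm. Define $N_\alpha(0)=0$ and
$$N_\alpha(w)=\inf\Bigl\{\sum_{r=1}^nd(a_r,\alpha(\xi_r)b_r):\ \xi_r\in\Gamma,\ \sum_{r=1}^n\xi_r=0\Bigr\}.$$
One may equally take the infimum over $n$-tuples in $H_\alpha$ with product $1$, by approximating the first $n-1$ entries. Hence
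$$H_\alpha=H_\beta\quad\Longrightarrow\quad N_\alpha=N_\beta.\tag{4}$$

**Lemma 5.1.** *$N_\alpha$ is subadditive and $C$-Lipschitz, where $C=2\operatorname{diam}M$.*

*Proof.* Concatenating tuples gives subadditivity. For a single pair $e=(a,b)$ it follows that $N_\alpha(w+e)\le N_\alpha(w)+C$.

It remains to show $N_\alpha(w)\le N_\alpha(w+e)+C$, and we may assume $w\ne0$. Given an admissible tuple $(\xi_1,\dots,\xi_n,\xi)$ for $w+e$, use $(\xi_1+\xi,\xi_2,\dots,\xi_n)$ for $w$. The first summand increases by at most
$$d(b_1,\alpha(\xi)b_1)\le d(a,\alpha(\xi)b)+C,$$
and the summand $d(a,\alpha(\xi)b)$ disappears. ∎

**Lemma 5.2.**

(a) *For every $\alpha_0$ and $\varepsilon>0$, all $\alpha$ in some neighbourhood of $\alpha_0$ satisfy $N_\alpha(w)\le N_{\alpha_0}(w)+\varepsilon|w|$ for all $w$.*

(b) *For generic $\alpha_0$ and every $\varepsilon>0$, all $\alpha$ in some neighbourhood of $\alpha_0$ satisfy $|N_\alpha(w)-N_{\alpha_0}(w)|\le\varepsilon|w|$ for all $w$.*

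*Proof.* By subadditivity we may define
$$N_\alpha^\infty(w)=\inf_{k\ge1}N_\alpha(kw)/k=\lim_kN_\alpha(kw)/k.$$
For fixed $w$, both $N_\alpha(w)$ and $N^\infty_\alpha(w)$ are infima of continuous functions of $\alpha$, so they are upper semicontinuous. In (b) we take $\alpha_0$ to be a continuity point of all these countably many functions.

Choose $0<\delta\le1$ with $(2+4C)\delta\le\varepsilon$. Choose $v_1,\dots,v_p\in\mathbb Z_{\ge0}^{M\times M}$ of a common norm $L\ge1$ such that the vectors $v_l/L$ are $\delta$-dense in the probability simplex. After replacing every $v_l$ by $kv_l$ for one large $k$, we may assume
$$N_{\alpha_0}(v_l)\le N^\infty_{\alpha_0}(v_l)+\delta L\qquad(1\le l\le p).\tag{5}$$
The finite set $W=\{w:|w|\le L/\delta\}$ contains all the $v_l$.

Suppose $w\notin W$, and write $n=|w|$. Choose $v=v_l$ with $|w/n-v/L|\le\delta$, and put $k=\lfloor n/L\rfloor$. Then $|w-kv|\le\delta n+L\le2\delta n$. Lemma 5.1 gives, for every $\alpha$,
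$$kN^\infty_\alpha(v)-2C\delta n\le N_\alpha(w)\le kN_\alpha(v)+2C\delta n.\tag{6}$$

For (a), take a neighbourhood in which $N_\alpha<N_{\alpha_0}+\delta$ on $W$. This handles $w\in W$. For $w\notin W$, (5) and (6) give
$$N_\alpha(w)-N_{\alpha_0}(w)\le k\bigl(N_\alpha(v)-N^\infty_{\alpha_0}(v)\bigr)+4C\delta n\le k(\delta+\delta L)+4C\delta n\le\varepsilon n.$$

For (b), shrink the neighbourhood so that also $N_\alpha>N_{\alpha_0}-\delta$ and $N^\infty_\alpha>N^\infty_{\alpha_0}-\delta$ on $W$. Again this handles $w\in W$. For $w\notin W$,
$$N_{\alpha_0}(w)-N_\alpha(w)\le k\bigl(N_{\alpha_0}(v)-N^\infty_\alpha(v)\bigr)+4C\delta n\le k(\delta L+\delta)+4C\delta n\le\varepsilon n.\qquad∎$$

**Lemma 5.3 (gluing).** *Let $\alpha\in\mathcal R(\Gamma)$, $\beta\in\mathcal R(\Lambda)$ and $\varepsilon>0$. There are $(\alpha',\beta')\in\mathcal C$ and $1$-Lipschitz maps $i,j:\mathbb U\to\mathbb U$ satisfying (2), with the following properties.*

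- *If $N_\alpha(w)\le N_\beta(w)+2\varepsilon|w|$ for all $w$, then $i$ is isometric.*
- *If $N_\beta(w)\le N_\alpha(w)+2\varepsilon|w|$ for all $w$, then $j$ is isometric.*

*Proof.* Consider the set $(\mathbb U\times\Lambda)\sqcup(\Gamma\times\mathbb U)$, whose points we write as $[x,\lambda]$ and $\langle\gamma,y\rangle$. Call the sets $\mathbb U\times\{\lambda\}$ the $\alpha$-sheets, and the sets $\{\gamma\}\times\mathbb U$ the $\beta$-sheets.

Join any two points of one sheet by an edge whose length is their distance in $\mathbb U$. For each $(\gamma,\lambda,m)\in\Gamma\times\Lambda\times M$, add a *bridge* of length $\varepsilon$ between
$$[\alpha(\gamma)m,\lambda]\quad\text{and}\quad\langle\gamma,\beta(\lambda)m\rangle.$$
The group $\Gamma\times\Lambda$ acts on this connected weighted graph by
$$(\gamma,\lambda)[x,\lambda']=[\alpha(\gamma)x,\lambda+\lambda'],\qquad(\gamma,\lambda)\langle\gamma',y\rangle=\langle\gamma+\gamma',\beta(\lambda)y\rangle.$$
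The metric quotient of the path pseudometric is separable. By (F4), embed it equivariantly in $\mathbb U$, obtaining $(\alpha',\beta')\in\mathcal C$. The maps $i(x)=[x,0]$ and $j(y)=\langle0,y\rangle$ are $1$-Lipschitz and satisfy (2).

By symmetry it suffices to prove the assertion about $i$. Take a path from $[x,0]$ to $[x',0]$, of length $\ell$. We must show $\ell\ge d(x,x')$. By the triangle inequality, we may assume that each visit to a sheet uses one edge, possibly of length zero. Suppose there are $n$ visits to $\beta$-sheets. The case $n=0$ is clear.

The $r$-th visit enters by a bridge $(\gamma_r,\lambda_{r-1},a_r)$ and leaves by a bridge $(\gamma_r,\lambda_r,b_r)$, where $\lambda_0=\lambda_n=0$. Let $w$ be the multiset of the pairs $(a_r,b_r)$. Then $\ell=\ell_1+\ell_2+2n\varepsilon$, where
$$\ell_1=d(x,\alpha(\gamma_1)a_1)+\sum_{r=1}^{n-1}d(\alpha(\gamma_r)b_r,\alpha(\gamma_{r+1})a_{r+1})+d(\alpha(\gamma_n)b_n,x'),$$
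$$\ell_2=\sum_{r=1}^nd(a_r,\beta(\lambda_r-\lambda_{r-1})b_r)\ \ge\ N_\beta(w).$$

Let $\xi_1,\dots,\xi_n\in\Gamma$ have sum $0$. Put $\sigma_r=\xi_1+\dots+\xi_r$, so that $\sigma_0=\sigma_n=0$. In $\mathbb U$, travel from $x$ to $x'$ through the successive points
$$\alpha(\sigma_{r-1}+\gamma_r)a_r,\quad\alpha(\sigma_r+\gamma_r)b_r\qquad(r=1,\dots,n).$$
The triangle inequality gives $d(x,x')\le\ell_1+\sum_rd(a_r,\alpha(\xi_r)b_r)$. Taking the infimum over the $\xi_r$,
$$d(x,x')\le\ell_1+N_\alpha(w)\le\ell_1+N_\beta(w)+2n\varepsilon\le\ell.\qquad∎$$

The next lemma is an analogue for $\mathbb U$ of Ageev's criterion, in the case of a direct product.

**Lemma 5.4.** *Under the projections $\mathcal C\to\mathcal R(\Gamma)$ and $\mathcal C\to\mathcal R(\Lambda)$, preimages of meager sets are meager.*

*Proof.* By symmetry, consider the first projection. Let $O=\mathcal C\cap(O_1\times O_2)$ be a nonempty basic open set. By Lemma 3.1, choose $(\alpha_0,\beta_0)\in\mathcal E\cap O$. Choose finite sets $0\in F\subseteq\Lambda$ and $\emptyset\ne M_0\subseteq\mathbb U$, and $\varepsilon>0$, such that $O_2$ contains every $\beta$ with
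$$d(\beta(\lambda)m,\beta_0(\lambda)m)<3\varepsilon\qquad(\lambda\in F,\ m\in M_0).$$
Put $M=\beta_0(F)M_0$. By Lemma 5.2(a) and (4), there is an open set $W$ with $\alpha_0\in W\subseteq O_1$ such that $N_\alpha\le N_{\beta_0}+\varepsilon|\cdot|$ for all $\alpha\in W$.

Fix $\alpha\in W$ and apply Lemma 5.3 to $(\alpha,\beta_0)$. The map $i$ is isometric, so there are $g_n\in G$ with $g_n\to i$. For $\lambda\in F$ and $m\in M_0$, (2) gives
$$d(\beta'(\lambda)im,\,i\beta_0(\lambda)m)\le d(im,jm)+d(j\beta_0(\lambda)m,\,i\beta_0(\lambda)m)\le2\varepsilon.$$
By (1), $g_n^{-1}\cdot\beta'\in O_2$ for large $n$, while $g_n^{-1}\cdot\alpha'\to\alpha$. So the projection of $O$ is dense in $W$, and Lemma 2.1 applies. ∎

**Proposition 5.5.** *For $G=\operatorname{Iso}(\mathbb U)$, good pairs are comeager in $\mathcal C$.*

*Proof.* Fix a countable dense set $D\subseteq\mathbb U$. By Lemmas 3.1 and 5.4, a generic pair $(\alpha_0,\beta_0)\in\mathcal C$ lies in $\mathcal E$, and both its coordinates satisfy Lemma 5.2(b) for every finite nonempty $M\subseteq D$.

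Fix such a pair, such an $M$, and $\varepsilon>0$. By (4), $N_{\alpha_0}=N_{\beta_0}$. Hence all $(\alpha,\beta)$ near $(\alpha_0,\beta_0)$ in the full product satisfy $|N_\alpha(w)-N_\beta(w)|\le2\varepsilon|w|$ for all $w$. For these pairs, both maps in Lemma 5.3 are isometric and so belong to $\overline G$. Thus these pairs are $(M,\varepsilon)$-amalgamable. ∎

## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* By Propositions 4.1 and 5.5, Proposition 3.2 applies to all three groups $G$ and all unbounded $\Gamma,\Lambda$.

First take $\Gamma=\Lambda=\mathbb Z$. By the Kuratowski–Ulam theorem there is $g_0\in G$ such that $H_g$ is conjugate to $H_{g_0}$ for generic $g$. Put $\mathbb A_G=H_{g_0}$.

Now take any unbounded $\Gamma$, and $\Lambda=\mathbb Z$. For generic $(\alpha,g)$, the group $H_\alpha$ is conjugate to $H_g$, and $H_g$ is conjugate to $\mathbb A_G$. By Kuratowski–Ulam again, $H_\alpha$ is conjugate to $\mathbb A_G$ for generic $\alpha$.

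It remains to show that a generic $H_\alpha$ equals its centralizer $C(\alpha)$. This is known in two of the three cases ([CS], [MT]), and the following argument covers all three. For open $O\subseteq G$, let
$$B_O=\{\alpha:C(\alpha)\cap O\ne\emptyset\text{ and }\alpha(\Gamma)\cap O=\emptyset\}.$$
Suppose $B_O$ is dense in a nonempty open set $W$. The condition $\alpha(\Gamma)\cap O=\emptyset$ is closed, so it holds throughout $W$. But $\mathcal C\cap(W\times O)$ is nonempty, so by Lemma 3.1 it contains a pair $(\alpha,g)$ with $g\in H_\alpha$. Then $\alpha(\Gamma)$ meets $O$, a contradiction.

Thus each $B_O$ is nowhere dense. Letting $O$ range over a countable base, we get $C(\alpha)=H_\alpha$ for generic $\alpha$. Hence $\mathbb A_G$ is maximal abelian. ∎

*Proof of Corollary C.* Let $\mathcal G$ be the set of $T$ for which $H_T$ is conjugate to $\mathbb A_{\operatorname{Aut}(\mu)}$. The first assertion follows from Theorem A. The stabilizer of a sub-$\sigma$-algebra is a closed subgroup of $\operatorname{Aut}(\mu)$. So is the stabilizer, under the diagonal action, of a measure on $X^n$ with all marginals equal to $\mu$. Hence the invariant sub-$\sigma$-algebras and the self-joinings of $T$ depend only on $H_T$. ∎

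## 7. Proof of Theorem B

By Theorem A we may study $\mathbb A_G$ through any unbounded group. We choose the locally finite group
$$\Gamma=\bigoplus_{m\ge2}\ \bigoplus_{k\in\mathbb N}\mathbb Z/m\mathbb Z.$$
The concentration estimate below is the one behind the theorem of Glasner and Furstenberg–Weiss that $L^0(\mathbb T)$ is Lévy [G].

Enumerate the cyclic summands, and let $F_n$ be the sum of the first $n$. Let $(V_n)$ be a decreasing base of open identity neighbourhoods in $G$. Let $\mathcal L_n$ be the set of $\alpha\in\mathcal R(\Gamma)$ for which there is a finite subgroup $K$, with $F_n\le K\le\Gamma$, such that
$$A\subseteq K,\ \ |A|\ge\frac{|K|}{n}\quad\Longrightarrow\quad|\{k\in K:\alpha(k)\in V_n\alpha(A)\}|\ge\Bigl(1-\frac1n\Bigr)|K|.\tag{7}$$
For fixed $K$ this is an open condition on $\alpha$. So $\mathcal L_n$ is open.

**Claim.** *$\mathcal L_n$ is dense.*

Let $O$ be a nonempty open set. By (F2) and Lemma 2.3, choose $\alpha\in O$ with values in a closed subgroup that we identify with $L^0(\mathbb T)$. Choose $p\ge n$ such that every homomorphism agreeing with $\alpha$ on $F_p$ lies in $O$. Choose $m\ge2$ with $mF_p=0$.

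On $L^0(\mathbb T)$ put $\rho(f,g)=\operatorname{Leb}\{f\ne g\}$. There is $r>0$ such that $\rho(f,1)<r$ implies $f\in V_n$. The finitely many functions in $\alpha(F_p)$ take values in the $m$-th roots of unity. So there is a finite partition $\mathcal Q$ of $[0,1]$, into sets of positive measure at most $r^2/n^2$, on whose cells all these functions are constant.

Let $L\cong(\mathbb Z/m\mathbb Z)^{\mathcal Q}$ be the group of $\mathcal Q$-measurable functions with values in the $m$-th roots of unity. Let $\mathbb P$ be the uniform measure on $L$. Choose a sum $J\cong L$ of cyclic summands of $\Gamma$ not occurring in $F_p$.

Define $\alpha'$ to agree with $\alpha$ on $F_p$, to map $J$ isomorphically onto $L$, and to be trivial on the other summands. Then $\alpha'\in O$. It maps $K=F_p\oplus J$ onto $L$, and so sends the uniform measure on $K$ to $\mathbb P$.

Let $A\subseteq K$ satisfy $|A|\ge|K|/n$. Then $B=\alpha'(A)$ has $\mathbb P(B)\ge1/n$. Put $u(f)=\rho(f,B)$ for $f\in L$. Changing the coordinate indexed by $Q\in\mathcal Q$ changes $u$ by at most $\operatorname{Leb}(Q)$. Revealing the independent coordinates one at a time writes $u-\mathbb Eu$ as a sum of orthogonal martingale differences with these bounds. Therefore
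$$\operatorname{Var}(u)\le\sum_{Q\in\mathcal Q}\operatorname{Leb}(Q)^2\le r^2/n^2.$$
On the other hand, $u$ vanishes on $B$. If $u'$ is an independent copy of $u$, then
$$\operatorname{Var}(u)=\tfrac12\mathbb E(u-u')^2\ge r^2\,\mathbb P(B)\,\mathbb P(u\ge r).$$
Hence $\mathbb P(u\ge r)\le1/n$. Since $u(f)<r$ implies $f\in V_nB$, (7) holds for $\alpha'$. This proves the claim.

By the claim and Theorem A, there is $\alpha\in\bigcap_n\mathcal L_n$ with $H_\alpha$ conjugate to $\mathbb A_G$. Let $K_n$ witness that $\alpha\in\mathcal L_n$. Choose $n_1<n_2<\cdots$ with $K_{n_l}\le F_{n_{l+1}}$. The finite groups $\alpha(K_{n_l})$ then increase, and their union $\alpha(\Gamma)$ is dense in $H_\alpha$. Applying (7) to the preimages of their subsets shows that their Haar measures concentrate. Thus $H_\alpha$, and hence $\mathbb A_G$, is a Lévy group. ∎

**Remark.** The proofs establish uniqueness without identifying $\mathbb A_G$ with a previously known group. By [S2], $\mathbb A_{\operatorname{Aut}(\mu)}$ is not isomorphic to $L^0(\mathbb T)$. We do not decide the further question in [CM, §8] of whether $\mathbb A_{\operatorname{Iso}(\mathbb U)}$ is isomorphic to Niemiec's universal valued abelian group.
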